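\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cF{\mathcal F}
\def\cN{\mathcal N}

\title[Optimal domains for the heat equation]{The Boundary Harnack principle and the regularity of optimal domains for the heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal domains of shape optimization problems governed by the heat equation are open, with $C^{1,\alpha}$ free boundary outside a singular set obeying the same dimension bound as in the Alt--Caffarelli problem. The source and the initial datum are arbitrary nonnegative bounded functions, and the running and terminal costs belong to a class of monotone nonlinear integrands. The main step is a Boundary Harnack Principle on every domain which is optimal for a functional measuring the Brownian paths it contains. No comparability between the state and the adjoint state is needed.
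\end{abstract}
\maketitle

\section{Introduction}

This paper develops a free boundary regularity theory for shape optimization problems with a parabolic state equation. Optimal sets exist among quasi-open sets by the theorem of Buttazzo and Dal Maso \cite{BDM}. We are not aware of an earlier result on their regularity, or even on their openness.

For elliptic state equations much is known, starting from \cite{AC}. When several state functions are involved, the Boundary Harnack Principle is used to reduce them to one; see \cite{ACS,CSY,MaTV}. Maiale, Tortone and Velichkov \cite{MTV} showed that this principle follows from density estimates together with the existence of a subharmonic state function comparable to the distance from the boundary. In \cite{BMMTV} this led to the first regularity theorem for an integral cost of the solution to a Poisson equation. There the cost is affine, the data are smooth, and the sources of the state and of the adjoint state are assumed comparable, so that either state can play the role of the distance.

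For the heat equation, the formal optimality condition is
\[
\int_0^T|\nabla u(t,x)|\,|\nabla p(t,x)|\,dt=1\qquad\text{on }\partial\Omega,
\]
where $u$ solves a forward equation and $p$ a backward one. It couples infinitely many functions which need not be comparable: $u$ may vanish at $t=0$, $p$ may vanish at $t=T$, and their sources may have disjoint supports. Optimality controls only an integral of \emph{products}. We show that this is enough.

Throughout, $D\subset\R^d$ is bounded and open, $d\ge2$, and $T>0$. For a quasi-open set $A\subset D$, let $P^A_t$ be the Dirichlet heat semigroup, with functions extended by zero outside $A$. We set
\[
\cR_A:=\int_0^\infty P^A_t\,dt,\qquad w_A:=\cR_A1,\qquad \cT(A):=\int_Dw_A,\qquad \langle f,g\rangle:=\int_Dfg .
\]
Given $u_0$ and $f$, the state function and the cost are
\begin{gather*}
u_A(t):=P^A_tu_0+\int_0^tP^A_{t-s}f(s)\,ds,\\
\cF(A):=\int_0^T\!\!\int_Dj\big(t,x,u_A(t,x)\big)\,dx\,dt+\int_Dk\big(x,u_A(T,x)\big)\,dx+|A| .
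\end{gather*}
We denote by $d^*$ the first dimension in which the Alt--Caffarelli functional has a non-flat one-homogeneous minimizer. One has $5\le d^*\le7$ by \cite{JS,DJ}, and $d^*=7$ according to the recent preprint \cite{O}. Our main result is the following.

\begin{theorem}\label{t:heat}
Suppose that:
\begin{enumerate}
\item[(a)] $u_0\in L^\infty(D)$ and $f\in L^\infty((0,T)\times D)$ are nonnegative;
\item[(b)] for $0\le s\le\|u_0\|_\infty+T\|f\|_\infty$, the functions $j(t,x,s)$ and $k(x,s)$ are Borel, and are bounded in $C^{1,\theta}$ as functions of $s$, uniformly in $(t,x)$, for some $\theta\in(0,1]$;
\item[(c)] there is $L\ge1$ such that, for $s\le s'$ in the same range,
\[
0\le-\partial_sj(t,x,s)\le-L\,\partial_sj(t,x,s'),\qquad 0\le-\partial_sk(x,s)\le-L\,\partial_sk(x,s').
\]
\end{enumerate}
Then $\cF$ has a minimizer among the quasi-open subsets of $D$. Every minimizer coincides, up to a set of zero capacity, with an open set $\Omega$ which is locally NTA in $D$. Outside a relatively closed set $\mathrm{Sing}$, the free boundary $\partial\Omega\cap D$ is locally a $C^{1,\alpha}$ hypersurface for some $\alpha>0$. The set $\mathrm{Sing}$ is empty if $d<d^*$, is locally finite if $d=d^*$, and has Hausdorff dimension at most $d-d^*$ if $d>d^*$.
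\end{theorem}

Condition (c) holds for costs which are nonincreasing and concave in $s$, such as $-g(t,x)s^m$ with $g\ge0$ and $m\ge1$. It also holds whenever the derivative lies between two negative constants. The choice $u_0=1$, $f=j=0$, $k=-cs$ gives the heat content at time $T$.

We deduce Theorem \ref{t:heat} from a Boundary Harnack Principle for a larger class of domains.

\begin{definition}[Survival functionals and optimal domains]\label{d:opt}
A \emph{survival functional} is a functional of the form
\[
S(A)=\int_\Sigma\big\langle g_\sigma,P^A_{\ell(\sigma)}f_\sigma\big\rangle\,d\nu(\sigma).
\]
Here $(\Sigma,\nu)$ is a measure space, $f_\sigma,g_\sigma:D\to[0,1]$ are jointly measurable, and the image of $\nu$ under the measurable map $\ell:\Sigma\to(0,\infty)$ is at most a multiple of $d\ell+\delta_T$. A quasi-open set $\Omega\subset D$ is \emph{$S$-optimal} if there are $\lambda,\Lambda>0$ such that, for quasi-open $A\subset D$,
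\[
S(A)-S(\Omega)\le\Lambda|A\setminus\Omega|\quad\text{if }A\supset\Omega,\qquad
S(\Omega)-S(A)\ge\lambda|\Omega\setminus A|\quad\text{if }A\subset\Omega .
\]
\end{definition}

\begin{theorem}[Boundary Harnack Principle]\label{t:bhp}
Let $\Omega$ be $S$-optimal for some survival functional $S$. After a modification on a set of zero capacity, $\Omega$ is open and locally NTA in $D$, and every $z_0\in\partial\Omega\cap D$ has the following properties.
\begin{enumerate}
\item[(i)] If two functions are positive and harmonic in $\Omega$ near $z_0$, and vanish continuously on $\partial\Omega$ near $z_0$, then their ratio is H\"older continuous up to $\partial\Omega$ near $z_0$.
\item[(ii)] $C^{-1}\operatorname{dist}(\cdot,\partial\Omega)\le w_\Omega\le C\operatorname{dist}(\cdot,\partial\Omega)$ in $\Omega$ near $z_0$.
\end{enumerate}
\end{theorem}

Thus a function comparable to the distance, which is the starting point in \cite{MTV}, is here obtained at the end.

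In Section \ref{s:chains} we turn optimality into Harnack chains, and in Section \ref{s:bhi} we prove Theorem \ref{t:bhp}. In Section \ref{s:had} we show that near any boundary point, singular or not, the variation of $S$ is a H\"older continuous multiple of the variation of $\cT$, up to a small error. In Section \ref{s:app} we conclude that, for a minimizer of $\cF$, the function $w_\Omega$ almost minimizes an Alt--Caffarelli functional. The same argument removes the comparability and smoothness assumptions of \cite{BMMTV} from the $C^{1,\alpha}$ theory for the Poisson equation.

\begin{remark}[Earlier ideas]
Adding and removing balls goes back to \cite{AC}, and Definition \ref{d:opt} is modelled on the sub- and supersolutions of \cite[Section 5.2]{MTV}. The use of the Alt--Caffarelli--Friedman formula to build Harnack chains is due to \cite{ACS}, and Lemma \ref{l:away} adapts \cite[Lemma 2.4]{MTV}. Lemma \ref{l:rhs} is a version of the Boundary Harnack Principle with right-hand side of \cite{AS}. The last step of the proof of Theorem \ref{t:heat} is the usual theory of almost-minimizers; see \cite{DET}.
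\end{remark}

\begin{remark}[Scope]
The signs in (a) and (c) are essential to the proof. We do not treat non-monotone costs, a prescribed volume, or the contact of $\partial\Omega$ with $\partial D$.
\end{remark}

\section{Density estimates and Harnack chains}\label{s:chains}

In Sections \ref{s:chains}--\ref{s:had}, the set $\Omega$ is $S$-optimal. All balls are centered in a fixed compact subset of $D$ and have radius below a threshold $r_0$. We may enlarge the compact set and decrease $r_0$ finitely many times. The constants $c,C>0$ may depend on the compact set and on the data, but not on the ball.

Let $X$ be the Brownian motion with generator $\Delta$. For a Borel quasi-open set $A$ we have
\[
P^A_tf(x)=\mathbb E_x[f(X_t);\,\tau_A>t],\qquad \tau_A:=\inf\{t>0:X_t\notin A\},
\]
and $\mathbb P_x(\tau_A>0)=1$ for quasi-every $x\in A$; see \cite[Chapter 4]{FOT}. Hence $S(A)$ is the mass of the paths $(X_t)_{0\le t\le\ell}$ contained in $A$, for the measure $f_\sigma(x)g_\sigma(X_\ell)\,d\mathbb P_x\,dx\,d\nu$. Time reversal exchanges $f_\sigma$ and $g_\sigma$.

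There are $c_0,C>0$, depending only on $D$, such that the kernel of $P^A_t$ is at most $Ct^{-d/2}e^{-c_0t}$ and
\begin{equation}\label{e:an}
\|P^A_tf\|_\infty+t\,\|\partial_tP^A_tf\|_\infty\le Ce^{-c_0t}\|f\|_\infty .
\end{equation}
For open $A$, this is the analyticity which follows from Gaussian domination \cite{Da,Ou}, combined with the boundedness of $D$. It extends to quasi-open sets because they are $\gamma$-limits of open sets.

We write $u_\sigma(t):=P^\Omega_tf_\sigma$ and $v_\sigma(t):=P^\Omega_tg_\sigma$, and often omit $\sigma$. These functions take values in $[0,1]$ and are subcaloric in $(0,\infty)\times\R^d$. Errors will be measured by
\[
e_{r,\alpha}(t):=\min\{1,r^2/t\}^\alpha e^{-c_0t/2},\qquad e_r:=e_{r,1}.
\]
For $\alpha\in(0,1]$ and $|s|\le r^2$ we have
\begin{equation}\label{e:err}
\int_\Sigma\int_0^{(\ell+s)_+}e_r(t)\,e_{r,\alpha}(\ell+s-t)\,dt\,d\nu\le C_\alpha r^{2+\alpha}.
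\end{equation}
Indeed, the inner integral is at most $Cr^{2+\alpha}\ell^{-\alpha/2}e^{-c_0\ell/2}$. This is clear if $\ell\le4r^2$. Otherwise, bound the two minima by $(r^2/t)^{1-\alpha/4}$ and $(r^2/(\ell+s-t))^{3/4}$.

\subsection{Adding and removing a ball}
Given $B_r=B_r(x)$, let $m(t)$ and $n(t)$ be the averages of $u(t)$ and $v(t)$ over $B_r$, with $m=n=0$ for $t\le0$. The quantity which replaces the state function is
\[
\Psi_s(x,r):=\int_\Sigma\int_\R m(t)\,n(\ell+s-t)\,dt\,d\nu,\qquad\Psi:=\Psi_0 .
\]
Adding and removing a ball produce different time lags $s$, so we first compare them.

\begin{lemma}\label{l:lag}
If $|s|,|s'|\le r^2$, then $\Psi_s(x,r)\le4\Psi_{s'}(x,r)+Cr^3$.
\end{lemma}
\begin{proof}
Let $h=s'-s$. By \eqref{e:an}, $|m(t+h)-m(t)|\le C_1e_r(t)$ for $t>0$. So either $m(t)\le2m(t+h)$ or $m(t)\le2C_1e_r(t)$, and the same holds for $n$. Thus, for $t,t'>0$,
\[
m(t)n(t')\le2m(t+h)n(t')+2m(t)n(t'+h)+4C_1^2e_r(t)e_r(t').
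\]
Take $t'=\ell+s-t$, integrate, and use \eqref{e:err}.
\end{proof}

\begin{lemma}[Adding a ball]\label{l:add}
Let $Z=B_r\setminus\Omega$. Let $p(x,r)$ be the infimum, over starting points in $B_r$, of the probability that $X$ hits $Z$ by time $r^2/2$ and before leaving $B_{2r}$. Then
\[
p(x,r)\,\Psi_{-r^2}(x,r)\le Cr^{2-d}|B_{2r}\setminus\Omega|,\qquad p(x,r)\ge c\big(|Z|/r^d\big)^{1-1/d},
\]
and $p(x,r)>0$ unless $Z$ has zero capacity.
\end{lemma}
\begin{proof}
For $0<t<\ell-r^2$, consider the paths which
\begin{itemize}
\item stay in $\Omega$ during $[0,t]$ and $[t+r^2,\ell]$;
\item lie in $B_r$ at the times $t$ and $t+r^2$, and stay in $B_{2r}$ in between;
\item hit $Z$ during $(t,t+r^2/2]$.
\end{itemize}
The heat kernel of $B_{2r}$ is at least $cr^{-d}$ on $\overline B_r\times\overline B_r$ for times in $[r^2/4,r^2]$. By the strong Markov property, for fixed $\sigma$ these paths have mass at least $c\,p\,r^dm(t)n(\ell-r^2-t)$. They lie in $\Omega\cup B_{2r}$ but not in $\Omega$. Since $t<\tau_\Omega\le t+r^2/2$, each path is counted for a set of $t$ of measure at most $r^2/2$. Therefore
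\[
c\,p\,r^{d-2}\Psi_{-r^2}\le S(\Omega\cup B_{2r})-S(\Omega)\le\Lambda|B_{2r}\setminus\Omega| .
\]

Next, consider the time spent in $Z$ before $r^2/2$ and before leaving $B_{2r}$. From any point of $B_r$ its mean is at least $cr^{2-d}|Z|$. From any point at all its mean is at most
\[
\int_0^{r^2}\min\{1,C|Z|t^{-d/2}\}\,dt\le Cr|Z|^{1/d}.
\]
The strong Markov property at the hitting time of $Z$ gives the lower bound on $p$.

Finally, if $Z$ has positive capacity, there is a set of positive measure of starting points in $B_{2r}$ from which $Z$ is hit with positive probability, by time $r^2/4$ and before leaving $B_{2r}$. The Markov property at time $r^2/4$ gives $p>0$.
\end{proof}

\begin{lemma}[Removing a ball]\label{l:rem}
If $|\Omega\cap B_{r/4}|\ge\frac12|B_{r/4}|$, then $\Psi(x,r)\ge cr^2$.
\end{lemma}
\begin{proof}
Let $\Omega'=\Omega\setminus\overline B_{r/4}$. By optimality, the paths which lie in $\Omega$ and meet $\overline B_{r/4}$ have mass $S(\Omega)-S(\Omega')\ge cr^d$. We bound this mass from above. Let $t_-$ and $t_+$ be the first and last times in $\overline B_{r/4}$, and let $h=\eps r^2$, with $\eps\in(0,\frac14)$ to be chosen.

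\emph{Paths with $\ell\le r^2$, or with both $t_-\le h$ and $t_+\ge\ell-h$.} Let $\chi(y)$ be the probability of hitting $\overline B_{r/4}$ from $y$ by time $r^2$, so that $\int\chi\le Cr^d$. For fixed $\sigma$, the mass is at most $Cr^d$ if $\ell\le r^2$. Otherwise, conditioning on $X_h$ and $X_{\ell-h}$, it is at most
\[
\langle\chi,P^D_{\ell-2h}\chi\rangle\le Cr^{2d}\ell^{-d/2}e^{-c_0\ell}.
\]
Both bounds are at most $Cr^{d+1}\ell^{-1/2}e^{-c_0\ell}$, so the total is at most $Cr^{d+1}$.

For the remaining paths $\ell>r^2$, and $t_->h$ or $t_+<\ell-h$. Time reversal exchanges these alternatives and preserves $\Psi$, so we consider only $t_->h$. Let $\mu$ be the law of $t_-$ on $\{t_-<\tau_\Omega\}$ under $f_\sigma(y)\,d\mathbb P_y\,dy$. Let $u'=P^{\Omega'}_tf_\sigma\le u$, and let $\eta$ be a standard cut-off, equal to $1$ on $B_{r/4}$ and supported in $B_{r/2}$. Dynkin's formula for $\eta(X_{t\wedge\tau_{\Omega'}})$ gives, for $0<t_0<t_1$,
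\begin{equation}\label{e:flux}
\mu\big((t_0,t_1]\big)\le\int\eta\,\big(u'(t_0)-u'(t_1)\big)+\frac C{r^2}\int_{t_0}^{t_1}\!\!\int_{B_{r/2}}u .
\end{equation}

\emph{Paths with $t_->\ell-h$.} By \eqref{e:flux}, and by \eqref{e:an} for $\Omega'$ and $\Omega$, we have $\mu((\ell-h,\ell])\le C\eps r^de^{-c_0\ell}$. The total is at most $C\eps r^d$.

\emph{Paths with $h<t_-\le\ell-h$.} Split $(h,\ell-h]$ into intervals $I_i$ with lengths in $[h/4,h/2]$. By \eqref{e:flux} and the strong Markov property, for fixed $\sigma$ the mass is at most
\[
Cr^d\sum_i\ \sup_{\overline I_i\times B_{r/2}}u\ \sup_{(\ell-\overline I_i)\times B_{r/2}}v\ \le\ C_\eps r^{d-4}\iint_{|t+t'-\ell|\le r^2}m(t)n(t')\,dt\,dt'.
\]
Here we used the mean value inequality for subcaloric functions, enlarging each time interval by $h/2$. By Lemma \ref{l:lag}, the total is at most $C_\eps r^{d-2}(\Psi+r^3)$.

Altogether, $cr^d\le C\eps r^d+C_\eps r^{d+1}+C_\eps r^{d-2}\Psi$. We choose first $\eps$ and then $r_0$ small.
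\end{proof}

\begin{proposition}\label{p:open}
Up to a set of zero capacity, $\Omega$ is open. Writing $\varrho=\operatorname{dist}(\cdot,\partial\Omega)$, we have
\begin{align}
&|B_r(z)\setminus\Omega|\ge cr^d\quad\text{and}\quad\Psi(z,r)\le Cr^2&&\text{for }z\in\partial\Omega,\label{e:dens}\\
&c\varrho(x)^2\le\Psi\big(x,\varrho(x)/2\big)\le C\varrho(x)^2&&\text{for }x\in\Omega,\ \varrho(x)\le r_0.\label{e:prod}
\end{align}
\end{proposition}
\begin{proof}
Let $\kappa(x,r)=r^{-d}|B_r(x)\setminus\Omega|$. If $\kappa(x,2r)\le\kappa_0$, with $\kappa_0$ small, then Lemmas \ref{l:rem} and \ref{l:lag} give $\Psi_{-r^2}(x,r)\ge cr^2$. By Lemma \ref{l:add},
\begin{equation}\label{e:kap}
c\,\kappa(x,r)^{1-1/d}\le p(x,r)\le C\kappa(x,2r).
\end{equation}
Decreasing $\kappa_0$, we get $\kappa(x,r)\le\frac12\kappa(x,2r)$. By iteration, $D\setminus\Omega$ has density zero at $x$.

If $\kappa(x,4r)\le2^{-d}\kappa_0$, this applies at every point of $B_{2r}(x)$, so $|B_{2r}(x)\setminus\Omega|=0$. Then $p(x,r)=0$ by \eqref{e:kap}, and $B_r(x)\setminus\Omega$ has zero capacity.

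Let $\Omega^\circ$ be the open set of points of $D$ with a neighborhood contained in $\Omega$ up to zero capacity. Then $\Omega^\circ\setminus\Omega$ has zero capacity. At each $x\in D\setminus\Omega^\circ$ we have $\kappa(x,r)>2^{-d}\kappa_0$ for all small $r$, so $\mathbb P_x(\tau_\Omega=0)=1$ by the zero--one law. Hence $\Omega\setminus\Omega^\circ$ has zero capacity too, and we replace $\Omega$ by $\Omega^\circ$.

This also proves the first bound in \eqref{e:dens}. It gives $p(z,r)\ge c$, and the second bound follows from Lemmas \ref{l:add} and \ref{l:lag}. The lower bound in \eqref{e:prod} is Lemma \ref{l:rem}. The upper bound follows from \eqref{e:dens} in a boundary ball of radius $2\varrho(x)$ containing $B_{\varrho(x)/2}(x)$.
\end{proof}

\subsection{A Hopf-type estimate}
For $z\in\partial\Omega$, let $\omega_{z,R}(x)$ be the probability that $X$, started at $x\in B_R(z)$, leaves $B_R(z)$ before $\Omega$. This function is harmonic in $\Omega\cap B_R(z)$, zero outside $\Omega$, and subharmonic in $B_R(z)$. Also, $\Delta u(t)\ge-Ce^{-c_0t}/t$ in $\R^d$ by \eqref{e:an}, and likewise for $v$. The mean value inequality and the density bound \eqref{e:dens}, iterated over dyadic scales, give $\alpha\in(0,1)$ with
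\begin{equation}\label{e:hol}
\omega_{z,R}\le C(\varrho/R)^\alpha\ \text{ in }B_{R/2}(z),\qquad u(t)+v(t)\le Ce_{R,\alpha}(t)\ \text{ in }B_{2R}(z).
\end{equation}
For the second bound, the iteration starts at radius $\min\{\sqrt t,r_0\}$.

Let $\hat u(t)$ and $\hat v(t)$ be the harmonic functions in $\Omega\cap B_R(z)$ with the boundary values of $u(t)$ and $v(t)$. By \eqref{e:an} and the maximum principle,
\begin{equation}\label{e:hat}
|u(t)-\hat u(t)|+|v(t)-\hat v(t)|\le Ce_R(t).
\end{equation}
For functions $a,b$ of $(\sigma,t)$, we write $[a,b]:=\int_\Sigma\int_0^\ell a(t)b(\ell-t)\,dt\,d\nu$.

\begin{lemma}\label{l:hopf}
For every $x\in\Omega\cap B_{R/2}(z)$,
\begin{align}
[\hat u(\cdot,x),\hat v(\cdot,x)]&\ge c\varrho(x)^2-CR^{2+\alpha},\label{e:low}\\
\omega_{z,R}(x)&\ge c_1\varrho(x)/R-CR^{\alpha/2}.\label{e:hopf}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{e:hol}, \eqref{e:hat} and \eqref{e:err}, replacing $u,v$ by $\hat u,\hat v$ changes $\Psi(x,\varrho(x)/2)$ by at most $CR^{2+\alpha}$. So \eqref{e:low} follows from \eqref{e:prod} and the mean value property.

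Let $U(t)$ and $V(t)$ be the suprema of $u(t)$ and $v(t)$ on $B_R(z)$. Each is at most $C$ times the average on $B_{2R}(z)$, plus $Ce_R(t)$. Hence, by \eqref{e:hol}, \eqref{e:err} and \eqref{e:dens},
\[
[U,V]\le C\Psi(z,2R)+CR^{2+\alpha}\le CR^2 .
\]
Since $\hat u\le U\omega_{z,R}$ and $\hat v\le V\omega_{z,R}$, the left-hand side of \eqref{e:low} is at most $CR^2\omega_{z,R}(x)^2$. This gives \eqref{e:hopf}.
\end{proof}

The estimate \eqref{e:hopf} no longer involves the states, and it is all that we need to build chains.

\subsection{Harnack chains close to and away from the boundary}

\begin{lemma}\label{l:close}
There is $K_0$ such that, for every $x\in\Omega$ with $\varrho(x)$ small, some $x'\in\Omega$ satisfies $\varrho(x')\ge2\varrho(x)$ and $|x'-x|\le K_0\varrho(x)$.
\end{lemma}
\begin{proof}
Let $r=\varrho(x)=|x-z|$ with $z\in\partial\Omega$. Set $R=Kr$ and $\omega=\omega_{z,R}$, and suppose that $\varrho<2r$ in $\Omega\cap B_{R/2}(z)$. By \eqref{e:dens}, $\omega(y)\le(1-c)\sup_{B_{4r}(y)}\omega$ for all $y\in B_{R/4}(z)$. Iterating, $\omega(x)\le Ce^{-cK}$. This contradicts \eqref{e:hopf} if we take $K$ large and then $r$ small.
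\end{proof}

\begin{lemma}\label{l:away}
For every $N\ge1$ there are $K,c_N>0$ such that the following holds for small $r$. If $z\in\partial\Omega$, any two points $x_1,x_2\in\Omega\cap B_{Nr}(z)$ with $\varrho(x_i)\ge r$ are joined by a curve in $\Omega\cap B_{Kr}(z)\cap\{\varrho\ge c_Nr\}$.
\end{lemma}
\begin{proof}
Take $z=0$, $K\ge8N$, $R=Kr$, $\omega=\omega_{0,R}$ and $s=c_1/(4K)$. For $r$ small depending on $K$, \eqref{e:hopf} gives $\omega(x_i)\ge2s$. On $\{\omega>s\}\cap B_{R/2}$ we have $\varrho\ge c(K)r$ by \eqref{e:hol}. So it suffices to choose $K$ such that $x_1$ and $x_2$ lie in the same component of this set.

Suppose that they lie in different components $O_1,O_2$. The functions $\psi_i=(\omega-s)\mathbf 1_{O_i}$ are continuous and subharmonic in $B_{R/2}$, and $\psi_1\psi_2=0$. Let
\[
\Phi(\rho):=\rho^{-4}\prod_{i=1,2}\int_{B_\rho}\frac{|\nabla\psi_i|^2}{|x|^{d-2}}\,dx .
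\]
The monotonicity formula of \cite{ACF}, in the form of \cite[Lemma 4.3]{ACS}, states that $\rho\Phi'/\Phi\ge G(\vartheta(\rho))$. Here $\vartheta(\rho)$ is the fraction of $\partial B_\rho$ on which both functions vanish, and $G\ge0$ is increasing and positive on $(0,1]$. Both functions vanish outside $\Omega$, so \eqref{e:dens} yields $\gamma>0$, independent of $K$, with
\[
\Phi(\rho)\le C(\rho/R)^\gamma\Phi(R/4)\le C(\rho/R)^\gamma R^{-4}\qquad\text{for }\rho\le R/4 .
\]
Now take $\rho=2Nr$. The mean value inequality and the Poincar\'e inequality, available by \eqref{e:dens}, give
\[
s^2\le\psi_i(x_i)^2\le C\rho^{2-d}\int_{B_\rho}|\nabla\psi_i|^2 .
\]
Hence $\Phi(\rho)\ge cN^{-4}R^{-4}$, and so $N^{-4}\le C(N/K)^\gamma$. This fails for large $K$.
\end{proof}

\begin{proposition}\label{p:nta}
$\Omega$ is locally NTA in $D$. That is, the interior and exterior corkscrew conditions and the Harnack chain condition hold at small scales on compact subsets of $D$.
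\end{proposition}
\begin{proof}
Each application of Lemma \ref{l:close} multiplies $\varrho$ by a factor in $[2,K_0+1]$, so the displacements in an iteration are dominated by a geometric series. Starting very near $z\in\partial\Omega$, we find, for each small $r$, a point
\[
x_{z,r}\in\Omega\cap B_r(z)\qquad\text{with}\qquad\varrho(x_{z,r})\ge cr .
\]
By Lemma \ref{l:away}, consecutive points of the iteration are joined by Harnack chains of bounded length. If $x,y\in\Omega$ satisfy $\varrho(x),\varrho(y)\ge2^{-i}|x-y|$, then at most $i$ steps bring each of them to distance at least $|x-y|$ from $\partial\Omega$. The resulting points are joined by Lemma \ref{l:away}, or by a segment if they are much closer to each other than to $\partial\Omega$.

Finally, the points $x_{z,r}$ show that $\partial\Omega$ is porous, so $|B_r(z)\cap\{\varrho<\eps r\}|\le C\eps^cr^d$. Together with \eqref{e:dens}, this gives exterior corkscrew points.
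\end{proof}

\section{Boundary Harnack Inequality: proof of Theorem \ref{t:bhp}}\label{s:bhi}

In Step 1 we compare harmonic functions. In Step 2 we allow a right-hand side, so that the comparison applies to $u(t)$ and $v(t)$. In Step 3 we obtain the linear growth.

\subsection{Step 1}
By Proposition \ref{p:nta}, the theorem of Jerison and Kenig \cite{JK} applies in its usual local form (see also \cite{DS}). It provides $M\ge2$ and $\beta\in(0,\frac12]$ with the following property. Let $y_1,y_2\ge0$ be continuous in $B_{Mr}(z)$, harmonic in $\Omega\cap B_{Mr}(z)$ and zero outside $\Omega$, with $y_2(x_{z,r})>0$. Set $Q=(y_1/y_2)(x_{z,r})$. Then, in $\Omega\cap B_r(z)$,
\begin{equation}\label{e:bhi}
y_2\le Cy_2(x_{z,r}),\qquad \frac QC\le\frac{y_1}{y_2}\le CQ,\qquad r^\beta\Big[\frac{y_1}{y_2}\Big]_{C^{0,\beta}}\le CQ .
\end{equation}
This proves Theorem \ref{t:bhp}(i).

Fix $z_0\in\partial\Omega\cap D$ and a small $R_0$, and set $h=\omega_{z_0,R_0}$. By \eqref{e:hopf} and the Harnack chains, $h>0$ in $\Omega$ near $z_0$. For $z\in\partial\Omega$ near $z_0$ and $r\ll R_0$, let $H(r):=h(x_{z,r})$. Then $H(r)$, $H(2r)$ and $\sup_{B_r(z)}h$ are comparable. We apply \eqref{e:bhi} to $\omega_{z,R}$ and $h$, noting that $\omega_{z,R}\le1$. With \eqref{e:hopf}, this gives
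\[
\frac{H(r)}{H(R)}\ge c\,\omega_{z,R}(x_{z,r})\ge c\,\frac rR-CR^{\alpha/2}\qquad\text{for }r\le R/M .
\]
Hence $H(R/K)\ge K^{-5/4}H(R)$ for a large fixed $K$ and all small $R$. By iteration,
\begin{equation}\label{e:grow}
H(r)\ge c\,(r/R)^{5/4}H(R)\qquad\text{for }r\le R\le r_0 .
\end{equation}

\subsection{Step 2}
Since the exponent in \eqref{e:grow} is below $2$, a bounded Laplacian is a lower order term.

\begin{lemma}\label{l:rhs}
Let $y$ be continuous on $\overline B_R(z)$ and zero outside $\Omega$, with $|\Delta y|\le L_0$ in $\Omega\cap B_R(z)$. Set $\cN=(\sup|y|+L_0R^2)/H(R)$. Then there is a number $a$ such that
\[
|a|\le C\cN,\qquad |y-ah|\le C\cN(r/R)^\beta H(r)\quad\text{in }B_r(z),\ \text{for all }r\le R .
\]
In particular, $|y|\le C\cN H(r)$ in $B_r(z)$.
\end{lemma}
\begin{proof}
Let $R_i=2^{-i}R$, and let $y_i$ be the harmonic function in $\Omega\cap B_{R_i}(z)$ with the boundary values of $y$. Put $\varphi_0=y_0$ and $\varphi_i=y_i-y_{i-1}$. Since $|y-y_i|\le L_0R_i^2$, \eqref{e:grow} gives
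\[
|y-y_i|+|\varphi_i|\le C\cN2^{-3i/4}H(R_i)\qquad\text{in }B_{R_i}(z).
\]
Each $\varphi_i$ is a difference of two nonnegative harmonic functions which vanish on $\partial\Omega$ and obey the same bound. By \eqref{e:bhi}, there is $a_i$ with $|a_i|\le C\cN2^{-3i/4}$ and
\[
|\varphi_i-a_ih|\le C\cN2^{-3i/4}(r/R_i)^\beta H(r)\qquad\text{in }B_r(z),\ \text{for }r\le R_i .
\]
Set $a=\sum_ia_i$. For $R_{n+1}<r\le R_n$, write $y=(y-y_n)+\sum_{i\le n}\varphi_i$ and add up the estimates, using $\beta<3/4$.
\end{proof}

\subsection{Step 3}
We claim that $cr\le H(r)\le Cr$. Let $B'$ be the ball with center $x_{z,r}$ and radius $\varrho(x_{z,r})/2$, so that $B'\subset B_{2r}(z)$.

For the lower bound, apply Lemma \ref{l:rhs} to $u(t)$ and $v(t)$ with $R=\min\{\sqrt t,r_0\}$. Since $H(R)\ge cR^{5/4}$, we get
\[
u(t)+v(t)\le CH(r)\,t^{-5/8}e^{-c_0t/2}\qquad\text{in }B_{2r}(z).
\]
When $2r>R$, this follows directly from \eqref{e:an} and $H(r)\ge cH(R)$. By \eqref{e:prod} on $B'$,
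\[
cr^2\le CH(r)^2\int_\Sigma\ell^{-1/4}e^{-c_0\ell/2}\,d\nu\le CH(r)^2 .
\]

For the upper bound, fix a small $R$, let $x^*=x_{z,R/M}$, and let $r\le R/(2M)$. By \eqref{e:bhi},
\[
\hat u(t,x_{z,r})\ge c\,\hat u(t,x^*)H(r)/H(R).
\]
For $t\ge R^2$, Lemma \ref{l:rhs} and \eqref{e:hat} give $|u(t)-\hat u(t)|\le Ce_R(t)H(r)/H(R)$ in $B'$. Therefore
\[
\frac1{|B'|}\int_{B'}u(t)\ge\big(c\,\hat u(t,x^*)-Ce_R(t)\big)_+\frac{H(r)}{H(R)} .
\]
For large $C$ this also holds when $t<R^2$, as the right-hand side is then zero. The same bound holds for $v$. We multiply the two bounds and use $(a-e)_+(b-e')_+\ge ab-ae'-be$. By \eqref{e:prod}, \eqref{e:low}, \eqref{e:hol} and \eqref{e:err},
\[
Cr^2\ge\big(cR^2-CR^{2+\alpha}\big)\frac{H(r)^2}{H(R)^2}.
\]
As $R$ is small and fixed, the claim follows.

By the Harnack chains, $c\varrho\le h\le C\varrho$ in $\Omega$ near $z_0$. The function $w_\Omega$ vanishes continuously on $\partial\Omega\cap D$ by \eqref{e:dens}, so Lemma \ref{l:rhs} gives $w_\Omega\le C\varrho$. Also, $w_\Omega$ dominates its harmonic replacement in $\Omega\cap B_{R_0}(z_0)$, which is positive wherever $h$ is. Hence $w_\Omega\ge ch$ near $z_0$ by \eqref{e:bhi}. This proves Theorem \ref{t:bhp}. \qed

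\section{H\"older continuity of the shape derivative}\label{s:had}

We now prove a Hadamard-type formula which holds at every boundary point and for arbitrary local perturbations. Write $w=w_\Omega$. Let $\varphi\in L^\infty(D;\mathbb C)$ and $z\in\partial\Omega$. We apply Lemma \ref{l:rhs} to $\cR_\Omega\varphi$ and to $w$, and use Step 3. This gives a number $a_z(\varphi)$, linear in $\varphi$, such that
\begin{align}
|\cR_\Omega\varphi-a_z(\varphi)w|&\le C\|\varphi\|_\infty r^{1+\beta}\qquad\text{in }B_r(z),\label{e:exp}\\
|a_z(\varphi)|&\le C\big(R^{-1}\|\cR_\Omega\varphi\|_\infty+R\|\varphi\|_\infty\big)\qquad\text{for all }R\le r_0.\label{e:a}
\end{align}
Comparing the expansions at $z$ and $z'$ at the point $x_{z,|z-z'|}$, we also get
\[
|a_z(\varphi)-a_{z'}(\varphi)|\le C\|\varphi\|_\infty|z-z'|^\beta .
\]
In this section $\Omega^-=\Omega\setminus\overline B_r(z)$, $\Omega^+=\Omega\cup B_r(z)$, and $A$ is any quasi-open set with $\Omega^-\subset A\subset\Omega^+$. We set
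\[
E:=\cR_A-\cR_\Omega,\qquad b_t:=\big(P^{\Omega^+}_t-P^{\Omega^-}_t\big)1,\qquad b:=\int_0^\infty b_t\,dt .
\]
Note that $\langle1,E1\rangle=\cT(A)-\cT(\Omega)$. Since $\tau_A$ and $\tau_\Omega$ lie between $\tau_{\Omega^-}$ and $\tau_{\Omega^+}$, for $|\varphi|\le1$ we have
\begin{equation}\label{e:dom}
|(P^A_t-P^\Omega_t)\varphi|\le b_t\le1,\qquad|E\varphi|\le b .
\end{equation}

\begin{proposition}\label{p:had}
There is a locally H\"older continuous function $q$ on $\partial\Omega\cap D$ such that, for all $z$, $r$ and $A$ as above,
\[
\big|S(A)-S(\Omega)-q(z)\big(\cT(A)-\cT(\Omega)\big)\big|\le Cr^{d+\beta/3},\qquad|\cT(A)-\cT(\Omega)|\le Cr^d .
\]
Moreover, for $\theta\in(0,1]$,
\begin{equation}\label{e:rem}
\int b^{1+\theta}+\int b_T^{1+\theta}+\int_0^T\!\!\int b_t^{1+\theta}\le Cr^{d+\theta\beta/3}.
\end{equation}
\end{proposition}

We first treat the resolvent.

\begin{lemma}\label{l:res}
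We have $\|b\|_1\le Cr^d$ and $\|b\|_2^2\le Cr^{d+1}$. If $|\varphi_1|,|\varphi_2|\le1$, then
\[
\langle\varphi_2,E\varphi_1\rangle=a_z(\varphi_1)a_z(\varphi_2)\langle1,E1\rangle+O(r^{d+\beta}).
\]
\end{lemma}
\begin{proof}
Let $\eta$ be a standard cut-off, equal to $1$ on $B_{3r/2}(z)$ and supported in $B_{2r}(z)$. For bounded $\varphi$, put
\[
y=\cR_\Omega\varphi,\qquad\xi=\cR_A\varphi-(1-\eta)y\in H^1_0(A),\qquad N(\varphi)=\sup_{B_{3r}(z)}|y|+r^2\|\varphi\|_\infty .
\]
Let $\psi\in H^1_0(A)$. Testing the equation of $y$ with $(1-\eta)\psi\in H^1_0(\Omega)$, we find
\[
\int\nabla\xi\cdot\nabla\psi=\int\big(\eta\varphi\psi-\psi\nabla y\cdot\nabla\eta+y\nabla\eta\cdot\nabla\psi\big)=:I_\varphi(\psi).
\]
By the Caccioppoli inequality for $y$,
\[
|I_\varphi(\psi)|\le Cr^{d/2-1}N(\varphi)\big(\|\nabla\psi\|_{L^2(B_{2r})}+r^{-1}\|\psi\|_{L^2(B_{2r})}\big).
\]
By \eqref{e:dens}, $\psi$ vanishes on a fixed fraction of $B_{Kr}(z)$ for a large fixed $K$, so $\|\psi\|_{L^2(B_{2r})}\le Cr\|\nabla\psi\|_2$. Taking $\psi=\bar\xi$ and recalling that $E\varphi=\xi-\eta y$, we get
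\begin{equation}\label{e:en}
\|\nabla\xi\|_2+\|\nabla E\varphi\|_2\le Cr^{d/2-1}N(\varphi).
\end{equation}
Moreover, $\langle\varphi_2,E\varphi_1\rangle=I_{\varphi_1}\big(\xi_2+(1-\eta)y_2\big)-\int\eta\varphi_2y_1$, and so
\begin{equation}\label{e:bil}
|\langle\varphi_2,E\varphi_1\rangle|\le Cr^{d-2}N(\varphi_1)N(\varphi_2).
\end{equation}
For $|\varphi|\le1$ we have $N(\varphi)\le Cr$ and, by \eqref{e:exp}, $N(\varphi-a_z(\varphi))\le Cr^{1+\beta}$. The expansion follows by bilinearity.

Taking $A=\Omega^\pm$ and $\varphi=\varphi_i=1$ in \eqref{e:en} and \eqref{e:bil} gives $\|b\|_1+\|\nabla b\|_2^2\le Cr^d$. Nash's inequality $\|b\|_2^{2+4/d}\le C\|\nabla b\|_2^2\|b\|_1^{4/d}$ then yields $\|b\|_2^2\le Cr^{d+2d/(d+2)}\le Cr^{d+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:had}]
Let
\[
J_A(\zeta):=(1+\zeta\cR_A)^{-1},\qquad G_A(\zeta):=\cR_AJ_A(\zeta).
\]
Then $G_A$ is the Laplace transform of $P^A_t$, and $J_A=1-\zeta G_A$. Set $c_2=c_0/2$. By \eqref{e:an}, there is $\phi>\pi/2$ such that $\|G_A(\zeta)\|\le C/|\zeta+c_2|$ for $|\arg(\zeta+c_2)|\le\phi$. This holds on $L^\infty$ and on $L^2$, uniformly in $A$.

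Let $\Gamma$ be the boundary of $\{|\zeta|>1,\ |\arg\zeta|<\phi\}$, and let $\Gamma_\ell=-c_2+\max\{1/\ell,c_2/2\}\,\Gamma$. The operators $J_A$ are uniformly bounded on $\Gamma_\ell$ and on $[1,\infty)$. For $|\gamma|\le1$ we have
\begin{equation}\label{e:cont}
P^A_\ell=\frac1{2\pi i}\int_{\Gamma_\ell}e^{\ell\zeta}G_A(\zeta)\,d\zeta,\qquad\int_{\Gamma_\ell}|e^{\ell\zeta}|(1+|\zeta|)^\gamma|d\zeta|\le C\ell^{-1-\gamma}e^{-c\ell}.
\end{equation}
Writing $J=J_\Omega$, the resolvent identity gives
\begin{equation}\label{e:id}
G_A-G_\Omega=J_AEJ=JEJ-\zeta JEJ_AEJ .
\end{equation}
Let $|f|,|g|\le1$. All these operators are symmetric for the bilinear pairing $\langle\cdot,\cdot\rangle$. By \eqref{e:dom} and Lemma \ref{l:res}, $|\langle EJg,J_AEJf\rangle|\le Cr^{d+1}$. Using the lemma again for $\langle Jg,EJf\rangle$, we obtain
\begin{equation}\label{e:G}
\langle g,(G_A-G_\Omega)f\rangle=a_z(Jf)\,a_z(Jg)\,\langle1,E1\rangle+O\big((1+|\zeta|)r^{d+\beta}\big).
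\end{equation}
Since $\cR_\Omega Jf=G_\Omega f$, the choice $R=r_0(1+|\zeta|)^{-1/2}$ in \eqref{e:a} gives $|a_z(Jf)|\le C(1+|\zeta|)^{-1/2}$. Integrating \eqref{e:G} as in \eqref{e:cont},
\begin{equation}\label{e:P}
\langle g,(P^A_\ell-P^\Omega_\ell)f\rangle=q_{\ell,f,g}(z)\,\langle1,E1\rangle+O\big(\ell^{-2}e^{-c\ell}r^{d+\beta}\big),
\end{equation}
where
\begin{gather*}
q_{\ell,f,g}(z):=\frac1{2\pi i}\int_{\Gamma_\ell}e^{\ell\zeta}a_z(Jf)a_z(Jg)\,d\zeta,\\
|q_{\ell,f,g}|\le Ce^{-c\ell},\qquad[q_{\ell,f,g}]_{C^{0,\beta}}\le C\ell^{-1/2}e^{-c\ell}.
\end{gather*}
Hence $q:=\int_\Sigma q_{\ell(\sigma),f_\sigma,g_\sigma}\,d\nu$ is H\"older continuous. It is real, because $\Gamma_\ell$ is symmetric under conjugation.

Short times are treated separately. Let $t_0=r^{\beta/3}$; we may assume $t_0<\min\{1,T\}$. By \eqref{e:G} with $\zeta=1/t_0$ and $A=\Omega^\pm$,
\begin{equation}\label{e:short}
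\int_0^{t_0}\|b_t\|_1\,dt\le e\,\big\langle1,(G_{\Omega^+}-G_{\Omega^-})(1/t_0)1\big\rangle\le C\big(t_0r^d+t_0^{-1}r^{d+\beta}\big)\le Cr^{d+\beta/3}.
\end{equation}
We integrate \eqref{e:P} over $\{\ell\ge t_0\}$, with error $Ct_0^{-2}r^{d+\beta}=Cr^{d+\beta/3}$. On $\{\ell<t_0\}$ the law of $\ell$ has bounded density. There both terms in \eqref{e:P} contribute at most $Cr^{d+\beta/3}$, by \eqref{e:dom}, \eqref{e:short} and $|\langle1,E1\rangle|\le\|b\|_1\le Cr^d$. This proves the first claim.

For $t\ge t_0$, \eqref{e:P} gives $\|b_t\|_1\le Cr^d$. The first equality in \eqref{e:id} and \eqref{e:cont} give $\|b_t\|_2^2\le Ct_0^{-2}r^{d+1}\le Cr^{d+2/3}$. Now \eqref{e:rem} follows from the inequality $\int y^{1+\theta}\le\|y\|_1^{1-\theta}\|y\|_2^{2\theta}$, applied to $b$ and to $b_t$ for $t\ge t_0$, and from \eqref{e:short} for $t<t_0$.
\end{proof}

\section{Applications}\label{s:app}

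\subsection{The heat equation: proof of Theorem \ref{t:heat}}

\emph{Existence.} By (a) and (c), $\cF(A)-|A|$ is nonincreasing under inclusion. It is also $\gamma$-continuous. Indeed, $\gamma$-convergence is norm convergence of $\cR_A$ on $L^2(D)$, and $P^A_t$ is a continuous function of $\cR_A$ for $t>0$. The sum of such a functional and the measure has a quasi-open minimizer \cite{BDM,BB}.

\emph{Minimizers are $S$-optimal.} Let $\Omega$ be any minimizer, and set
\begin{gather*}
g:=-\partial_sj(t,x,u_\Omega),\qquad g_T:=-\partial_sk(x,u_\Omega(T)),\\
S(A):=\int_0^T\langle g(t),u_A(t)\rangle\,dt+\langle g_T,u_A(T)\rangle .
\end{gather*}
Inserting the formula for $u_A$, we see that $S$ is a survival functional. The term $\langle g_T,P^A_Tu_0\rangle$ gives an atom at $\ell=T$, and the other three terms give bounded densities in $\ell$. By (c),
\[
0\le\cF(A)-\cF(\Omega)\le\begin{cases}-L^{-1}\big(S(A)-S(\Omega)\big)+|A\setminus\Omega|&\text{if }A\supset\Omega,\\ L\big(S(\Omega)-S(A)\big)-|\Omega\setminus A|&\text{if }A\subset\Omega.\end{cases}
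\]
Thus Theorem \ref{t:bhp} and Proposition \ref{p:had} apply. In particular, $\Omega$ is open and locally NTA. The function $w=w_\Omega$ is comparable to $\varrho$ near the free boundary, and hence is locally Lipschitz in $D$.

\emph{Almost-minimality of $w$.} Let $z$, $r$ and $A$ be as in Section \ref{s:had}, and let $\beta'=\theta\beta/3$. By \eqref{e:dom}, $|u_A(t)-u_\Omega(t)|\le C(b_t+b)$. Taylor's formula, (b) and Proposition \ref{p:had} give
\begin{equation}\label{e:min}
0\le\cF(A)-\cF(\Omega)\le-q(z)\big(\cT(A)-\cT(\Omega)\big)+|A|-|\Omega|+Cr^{d+\beta'}.
\end{equation}
For $A=\Omega^-$ we have $|\Omega|-|A|\ge cr^d$ and $0\le\cT(\Omega)-\cT(A)\le Cr^d$. Hence $q(z)\ge c>0$.

Now let $v\ge0$ with $v-w\in H^1_0(B_r(z))$, and take $A=\{v>0\}$. We have $\cT(A)\ge\int(2v-|\nabla v|^2)$, with equality for the pair $(\Omega,w)$. Since $\int_{B_r(z)}w\le Cr^{d+1}$, \eqref{e:min} becomes
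\begin{equation}\label{e:am}
\int_{B_r(z)}\Big(|\nabla w|^2+\frac{\mathbf 1_{\{w>0\}}}{q(z)}\Big)\le\int_{B_r(z)}\Big(|\nabla v|^2+\frac{\mathbf 1_{\{v>0\}}}{q(z)}\Big)+Cr^{d+\beta'}.
\end{equation}

\emph{Blow-up limits.} The function $w$ is Lipschitz and non-degenerate, and satisfies \eqref{e:am}. By the standard compactness argument \cite[Chapter 6]{V}, the rescalings $w(z+r\,\cdot)/r$ subconverge as $r\to0$, together with their free boundaries, to nonzero global minimizers of the Alt--Caffarelli functional with constant $1/q(z)$. Let $W(r)$ be $r^{-d}$ times the left-hand side of \eqref{e:am}, minus $r^{-d-1}\int_{\partial B_r(z)}w^2$. As in \cite{W}, we use the one-homogeneous extension of $w|_{\partial B_r(z)}$ in \eqref{e:am} and get
\[
W'(r)\ge r^{-d-2}\int_{\partial B_r(z)}\big((x-z)\cdot\nabla w-w\big)^2-Cr^{\beta'-1}.
\]
Since $W$ is bounded, all blow-up limits are one-homogeneous.

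\emph{Regular points.} Suppose that $\varphi$ is smooth, that $\nabla\varphi(z)\ne0$, and that $\varphi_+$ touches $w$ from below or from above at $z\in\partial\Omega$. Then $(\nabla\varphi(z)\cdot x)_+$ touches each blow-up limit from the same side. Minimizers are viscosity solutions \cite[Proposition 7.1]{V}, so $w$ is a viscosity solution of
\[
-\Delta w=1\ \text{ in }\Omega,\qquad|\nabla w|=q^{-1/2}\ \text{ on }\partial\Omega\cap D .
\]
Here $q$ is positive and H\"older continuous. By De Silva's theorem \cite[Theorem 1.1]{D}, the free boundary of such a solution is a $C^{1,\alpha}$ graph near any point at which a sufficiently small rescaling is sufficiently close to a half-plane solution. Let $\mathrm{Sing}$ be the set of points with no half-plane blow-up. It is then relatively closed, and the free boundary is $C^{1,\alpha}$ outside it.

\emph{Singular points.} If $d<d^*$, every blow-up is a half-plane solution, so $\mathrm{Sing}=\emptyset$. By De Silva's theorem, limits of singular points of the rescalings are singular points of the blow-up. By \cite{W}, the singular set of a minimizer is discrete if $d=d^*$, and has dimension at most $d-d^*$ if $d>d^*$.

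If $d=d^*$ and singular points accumulated at some $z\in D$, then a blow-up at $z$ would have a singular ray, which is impossible. If $d>d^*$ and $\mathcal H^s(\mathrm{Sing})>0$, we blow up at a point of positive upper $\mathcal H^s_\infty$-density. We obtain a minimizer whose singular set has positive $\mathcal H^s$ measure, so $s\le d-d^*$. \qed

\subsection{The Poisson equation}
The proof also covers the stationary problem, with no relation between the source and the cost.

\begin{theorem}
Let $0\le f\in L^\infty(D)$, and let $k(x,s)$ satisfy {\rm(b)} and {\rm(c)} for $0\le s\le\|\cR_Df\|_\infty$. Then the conclusions of Theorem \ref{t:heat} hold for the functional $A\mapsto\int_Dk(x,\cR_Af)\,dx+|A|$.
\end{theorem}
\begin{proof}
Existence follows as before. Given a minimizer $\Omega$, let $g=-\partial_sk(x,\cR_\Omega f)$. Then $S(A)=\int_0^\infty\langle g,P^A_\ell f\rangle\,d\ell$ is a survival functional, and $\Omega$ is $S$-optimal by (c). Since $|\cR_Af-\cR_\Omega f|\le Cb$, Proposition \ref{p:had} gives \eqref{e:min}. The rest of the proof is unchanged.
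\end{proof}

\end{document}
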